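\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=3.15cm,right=3.15cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\RePart}{\operatorname{Re}}

\title[Calabi's problem in genus one: a short proof]
{A Complex Structure on \(\T^2\times S^4\)\\
from Two Connection Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Gao, Tang and Yan that
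\(\T^2\times S^4\) is a complex threefold fibred over \(\Pone\) by
complex two-tori, with two elliptic curves as critical locus. The
complex structure is defined directly on the standard smooth product
by a decomposable three-form. No singular fibre has to be filled in,
and no manifold has to be identified.
\end{abstract}

\maketitle

\section{Introduction}

Although \(S^4\) is not almost complex, its product with any closed
orientable surface is. Calabi \cite{Calabi} observed this and raised
the question of whether these products are complex manifolds. For
genus zero, see the recent preprints \cite{LLZ,GFL}. Genus one was
settled by Gao, Tang and Yan \cite{GTY}, and this paper gives a short
new proof of their theorem. We write \(\T^2=\C/(\Z+i\Z)\) and
\(\Pone=\C\cup\{\infty\}\).

The proof in \cite{GTY} builds a threefold first and recognizes it
afterwards. A period matrix gives a family of two-tori over \(\C^*\),
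a degenerating relative of the families of Blanchard \cite{Blanchard},
Calabi \cite{Calabi} and Sommese \cite{Sommese}. Each end is completed
by a quotient of an infinite chain of charts, and the two completions
are glued by a translation. A deformation argument splits the result
as \(\T^2\times Y\). The factor \(Y\) is shown to be a homotopy sphere,
and a product theorem of Hirsch then replaces it by \(S^4\). The sequel
\cite{GTY2} makes this splitting equivariant and applies it to other
products with \(S^4\). A period model is also studied numerically in
\cite{HSSS}.

We work on \(\T^2\times S^4\) from the start. The map to \(\Pone\)
comes from the Matsumoto--Fukaya fibration \(S^4\to S^2\)
\cite{Matsumoto}, a perturbation of the Hopf map composed with its
suspension. Di Scala, Kasuya and Zuddas \cite{DKZ} used this fibration
to construct complex structures on \(\R^4\). From \cite{GTY} we keep
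the idea of varying the fibres as in a twistor family, so that \(\T^2\)
has opposite orientations over \(0\) and \(\infty\); see
Remark~\ref{rem:comparison}. We use none of the results of that paper.
Our three-form is modelled on the twistor description \cite{HKLR} of
the Gibbons--Hawking metrics \cite{GH}. Its nondegeneracy comes from a
large constant, as in Thurston's construction of symplectic forms
\cite{Thurston}.

The statement to be proved is \cite[Theorem~1.1]{GTY}, with the
diffeomorphism there taken to be the identity.

\begin{theorem}\label{thm:main}
The smooth manifold \(X=\T^2\times S^4\) carries a complex structure
and a holomorphic surjection \(g:X\to\Pone\) with the following
properties:
\begin{enumerate}
\item the regular fibres of \(g\) are complex tori of dimension \(2\);
\item the critical points of \(g\) form two disjoint complex tori of
dimension \(1\), one in \(g^{-1}(0)\) and one in \(g^{-1}(\infty)\).
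\end{enumerate}
\end{theorem}

The structure we obtain is also invariant under the translations of
\(\T^2\) and under a linear circle action on \(S^4\).

Here is the plan of the proof. The two maps in \(S^4\to S^3\to\Pone\)
are circle bundles, except at the poles of \(S^4\). Let \(\alpha\) be a
complex-valued connection form for the first, and \(\eta\) a real
connection form for the second. With \(q\) the coordinate on \(\Pone\),
\(w\) the coordinate on \(\T^2\), and \(c\) a real constant, put
\[
 \Omega=dq\wedge\bigl(\alpha+ic\,(\eta-q\,d\bar w)\bigr)
          \wedge\bigl(dw+2q\,\eta-q^2\,d\bar w\bigr).
\]
This form is closed as soon as \(dq\wedge d\alpha=0\), which we arrange
by solving one \(\bar\partial\)-equation on \(\Pone\). At a pole, the
zero of \(dq\) cancels the singularity of \(\alpha\). Finally,
\(\Omega\wedge\overline\Omega\) is affine in \(c\), and it vanishes
nowhere when \(c\) is large and of the right sign.

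Apart from elementary facts about manifolds, we use two classical
results.
\begin{itemize}
\item[(D)] Every smooth \((0,1)\)-form on \(\Pone\) equals
\(\bar\partial V\) for some smooth function \(V:\Pone\to\C\)
\cite[Sections~13 and~15]{Forster}.
\item[(NN)] An almost complex structure is induced by a holomorphic
atlas if, for every local \((1,0)\)-form \(\gamma\), the form
\(d\gamma\) has no \((0,2)\)-component \cite{NN}.
\end{itemize}

Section~\ref{sec:fibration} describes the fibration of \(S^4\), and
Section~\ref{sec:connections} chooses the connection forms. The complex
structure is constructed in Section~\ref{sec:structure}.
Section~\ref{sec:fibres} reads off the fibres and the critical locus,
which finishes the proof of Theorem~\ref{thm:main}.

\section{The torus fibration of the four-sphere}\label{sec:fibration}

In this section we write down the Matsumoto--Fukaya fibration in a form
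that is exactly a product of two coordinates near each critical point.
The index \(j\) always takes the values \(0\) and \(\infty\). We cover
\(\Pone\) by \(U_0=\Pone\setminus\{\infty\}\) and
\(U_\infty=\Pone\setminus\{0\}\), with coordinates \(q_0=q\) and
\(q_\infty=q^{-1}\).

We use the model
\[
 S^4=\{(x,y,t)\in\C^2\times\R:(|x|^2+|y|^2)^2+t^2=1\}.
\]
Each ray from the origin meets this hypersurface once and transversely,
so radial projection is a diffeomorphism onto the round sphere. The
circle acts by \((x,y,t)\mapsto(e^{is}x,e^{-is}y,t)\), with generating
vector field \(\xi\) and fixed points \(p_0=(0,0,1)\) and
\(p_\infty=(0,0,-1)\). Let \(S^3\subset\C^2\) be the unit sphere, and
define the smooth surjection
\[
 \sigma:S^4\longrightarrow S^3,\qquad
 \sigma(x,y,t)=(u,v)=\bigl(2xy,\ t+i(|x|^2-|y|^2)\bigr).
\]
The Hopf map \((x,y)\mapsto(2xy,|x|^2-|y|^2)\) is a principal circle
bundle \(\C^2\setminus\{0\}\to\R^3\setminus\{0\}\), and the image of
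\((x,y)\) has length \(|x|^2+|y|^2\). Hence \(\sigma\) restricts to a
principal circle bundle
\[
 S^4\setminus\{p_0,p_\infty\}\longrightarrow S^3\setminus\{(0,\pm1)\}.
\]

\begin{proposition}\label{prop:fibration}
There is a principal circle bundle \(h:S^3\to\Pone\) such that
\(f=h\circ\sigma\) has the following form near the poles. Around
\(p_j\) there is a smooth chart \((x,y_j)\), centred at \(p_j\), in
which the circle acts by \((e^{is}x,e^{-is}y_j)\) and
\begin{equation}\label{eq:node}
 q_j\circ f=xy_j.
\end{equation}
These two charts induce opposite orientations on \(S^4\).
\end{proposition}

\begin{proof}
Choose a smooth function \(\chi:\R\to\R\) equal to \(1\) near \(1\) and
to \(-1\) near \(-1\). The shear
\[
 (u,v)\longmapsto\bigl(u+\epsilon\chi(\RePart v)\,v,\ v\bigr)
\]
preserves \(\C^2\setminus\{0\}\). Followed by radial projection, it
gives maps \(\Phi_\epsilon:S^3\to S^3\) depending smoothly on
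\(\epsilon\), and \(\Phi_0\) is the identity. The diffeomorphisms of a
closed manifold form a \(C^1\)-open set, so we may fix \(\epsilon>0\)
for which \(\Phi_\epsilon\) is a diffeomorphism. Composing
\(\Phi_\epsilon\) with the Hopf bundle \((u,v)\mapsto u/v\), and then
with a M\"obius transformation, gives the principal circle bundles
\[
 k=\frac uv+\epsilon\chi(\RePart v),\qquad
 h=\frac{k-\epsilon}{k+\epsilon}.
\]
We have \(k\circ\sigma=2xy/v+\epsilon\) near \(p_0\), and
\(k\circ\sigma=2xy/v-\epsilon\) near \(p_\infty\). Thus
\eqref{eq:node} holds with
\[
 y_0=\frac{y}{xy+\epsilon v},\qquad
 y_\infty=\frac{y}{xy-\epsilon v}.
\]
Each denominator is circle invariant and equals \(\epsilon\) at the
corresponding pole. So the action has the stated form, and
\(dy_j=\epsilon^{-1}dy\) at \(p_j\). Hence \((x,y_j)\) is a chart near
\(p_j\), oriented in the same way as \((x,y)\). The outward normal of
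\(S^4\) is \(\partial_t\) at \(p_0\) and \(-\partial_t\) at
\(p_\infty\), so \((x,y)\) gives opposite orientations at these points.
\end{proof}

Away from the poles, \(f\) is a composition of submersions. By
\eqref{eq:node}, its critical points are therefore exactly \(p_0\) and
\(p_\infty\), with \(f(p_j)=j\). For \(q\in\C^*\), the fibre
\(f^{-1}(q)\) is a circle bundle over a circle. In particular, it is
compact and connected.

\section{Construction of the connection forms}\label{sec:connections}

We next choose connections on the two circle bundles whose curvatures
vanish modulo \(dq\). From now on, pullbacks are omitted from the
notation. For forms on a manifold mapping to \(\Pone\), we write
\[
 \gamma\equiv\gamma'\qquad\text{if}\qquad
 dq_j\wedge(\gamma-\gamma')=0\ \text{ over }U_j,\quad j=0,\infty.
\]
The two conditions agree over \(\C^*\), where
\(dq_\infty=-q^{-2}dq_0\).

Let \(\rho_s\), \(s\in\R/2\pi\Z\), be the principal action of \(h\) on
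\(S^3\), and let \(R\) be its generator. Fix a real connection form
\(\eta\), that is, an invariant one-form with \(\eta(R)=1\). Since
\(d\eta\) is pulled back from \(\Pone\),
\begin{equation}\label{eq:eta}
 d\eta\equiv0.
\end{equation}
The connection on the other bundle needs a correction, which the next
lemma provides.

\begin{lemma}\label{lem:correction}
For every smooth complex two-form \(F\) on \(S^3\), there is a smooth
complex one-form \(\beta\) on \(S^3\) with \(d\beta\equiv F\).
\end{lemma}

\begin{proof}
The forms \(dq_j,d\bar q_j,\eta\) are a complex coframe on
\(h^{-1}(U_j)\). Hence \(F\equiv\kappa_j\,d\bar q_j\wedge\eta\) there,
for a unique smooth function \(\kappa_j\). Set
\[
 a_j=\frac1{2\pi}\int_0^{2\pi}\kappa_j\circ\rho_s\,ds,\qquad
 b_j=\frac1{2\pi}\int_0^{2\pi}s\,(\kappa_j\circ\rho_s)\,ds.
\]
Then \(a_j\) is a function on \(U_j\), and integration by parts gives
\(Rb_j=\kappa_j-a_j\).

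By uniqueness, \(\kappa_0=-\bar q^{-2}\kappa_\infty\) over \(\C^*\).
The same relation holds for \(a_j\) and for \(b_j\), because \(q\) is
constant on the orbits. Thus the forms \(a_j\,d\bar q_j\) define a
global \((0,1)\)-form on \(\Pone\), which equals \(\bar\partial V\) for
some \(V\) by (D). Likewise, the forms \(b_j\,d\bar q_j\) define a
global one-form on \(S^3\). Put \(\beta=V\eta-b_j\,d\bar q_j\). By
\eqref{eq:eta},
\[
 d\beta\equiv a_j\,d\bar q_j\wedge\eta-(Rb_j)\,\eta\wedge d\bar q_j
 =\kappa_j\,d\bar q_j\wedge\eta\equiv F.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:alpha}
There is a circle-invariant complex one-form \(\alpha\) on
\(S^4\setminus\{p_0,p_\infty\}\) such that:
\begin{enumerate}
\item \(\alpha(\xi)=1\) and \(d\alpha\equiv0\);
\item \(dq_j\wedge\alpha\) extends to a smooth two-form \(\omega_j\) on
\(f^{-1}(U_j)\), whose value at \(p_j\) is \(i\,dx\wedge dy_j\).
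\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. A connection that is standard near the poles.}
On a punctured neighbourhood of \(p_j\), the form
\[
 \theta_j=\frac{\bar x\,dx-\bar y_j\,dy_j}{i(|x|^2+|y_j|^2)}
\]
is invariant and satisfies \(\theta_j(\xi)=1\). Since
\(dq_j=y_j\,dx+x\,dy_j\),
\begin{equation}\label{eq:cancellation}
 dq_j\wedge\theta_j=i\,dx\wedge dy_j.
\end{equation}
The right side is closed, so \(d\theta_j\equiv0\). Patch \(\theta_0\)
and \(\theta_\infty\) with any connection form of \(\sigma\), using an
invariant partition of unity. This gives an invariant complex one-form
\(\theta\) on \(S^4\setminus\{p_0,p_\infty\}\) with \(\theta(\xi)=1\)
and with \(\theta=\theta_j\) near \(p_j\).

\smallskip
\noindent\emph{Step 2. The correction.}
The form \(d\theta\) is invariant, and \(\iota_\xi d\theta=0\) by
Cartan's formula. It therefore descends to
\(S^3\setminus\{(0,\pm1)\}\), where \(d\theta\equiv0\) on punctured
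neighbourhoods of the two missing points. Multiply it by a smooth
function that is \(0\) near these points and \(1\) outside those
neighbourhoods. The result is a smooth two-form \(F\) on all of
\(S^3\), and \(F\equiv d\theta\) away from the two points.

Take \(\beta\) from Lemma~\ref{lem:correction} and put
\(\alpha=\theta-\beta\). As \(\beta\) is pulled back from \(S^3\), it is
smooth on all of \(S^4\), invariant, and zero on \(\xi\). This proves
(1). Near \(p_j\), equation \eqref{eq:cancellation} gives
\[
 dq_j\wedge\alpha=i\,dx\wedge dy_j-dq_j\wedge\beta.
\]
The right side is smooth across \(p_j\), and \(dq_j\) vanishes at
\(p_j\). This proves (2).
\end{proof}

\section{Construction of the complex structure}\label{sec:structure}

This section combines \(\alpha\) and \(\eta\) with the coordinate \(w\)
on \(\T^2\). Let \(g:X=\T^2\times S^4\to\Pone\) be the projection to
\(S^4\) followed by \(f\), and write
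\[
 X_j=g^{-1}(U_j),\qquad C_j=\T^2\times\{p_j\},\qquad
 X^*=X\setminus(C_0\cup C_\infty).
\]

\subsection{An integrability criterion}

The following consequence of (NN) is standard; compare \cite{Hitchin}.

\begin{lemma}\label{lem:criterion}
Let \(\Omega\) be a smooth closed complex three-form on a six-manifold.
Suppose that, at every point, \(\Omega\) is a product of three complex
covectors and \(\Omega\wedge\overline\Omega\ne0\). Then the manifold
has a unique complex structure whose \((1,0)\)-covectors are those
\(\gamma\) with \(\gamma\wedge\Omega=0\).
\end{lemma}

\begin{proof}
Write \(\Omega=\gamma_1\wedge\gamma_2\wedge\gamma_3\) at a point. These
three covectors and their conjugates form a basis of the complexified
cotangent space, and the kernel of \(\gamma\mapsto\gamma\wedge\Omega\)
is spanned by \(\gamma_1,\gamma_2,\gamma_3\). The kernels have constant
rank, so they form a smooth subbundle, complementary to its conjugate.
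This defines an almost complex structure for which \(\Omega\) is a
nowhere vanishing \((3,0)\)-form. If \(\gamma\) is a local
\((1,0)\)-form, differentiating \(\gamma\wedge\Omega=0\) gives
\(d\gamma\wedge\Omega=0\). Hence \(d\gamma\) has no
\((0,2)\)-component, and (NN) applies.
\end{proof}

\subsection{The three-form}

Put \((w_0,\eta_0)=(w,\eta)\) and
\((w_\infty,\eta_\infty)=(\bar w,-\eta)\). For \(c\in\R\), define smooth
forms on \(X_j\) by
\begin{gather*}
 \varphi_j=dw_j+2q_j\eta_j-q_j^2\,d\bar w_j,\qquad
 \psi_j=\eta_j-q_j\,d\bar w_j,\\
 \Omega_j=(\omega_j+ic\,dq_j\wedge\psi_j)\wedge\varphi_j.
\end{gather*}
Both \(q_j\) and \(dq_j\) vanish at the points of \(C_j\). Hence
Proposition~\ref{prop:alpha} gives
\begin{equation}\label{eq:factors}
 \Omega_j=
 \begin{cases}
  dq_j\wedge(\alpha+ic\,\psi_j)\wedge\varphi_j
    &\text{at points of }X_j\setminus C_j,\\
  i\,dx\wedge dy_j\wedge dw_j
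    &\text{at points of }C_j.
 \end{cases}
\end{equation}

\begin{proposition}\label{prop:structure}
For a suitable \(c\in\R\), there is a complex structure on \(X\) for
which each \(\Omega_j\) is a nowhere vanishing \((3,0)\)-form on
\(X_j\).
\end{proposition}

\begin{proof}
By \eqref{eq:factors}, \(\Omega_j\) is a product of three covectors at
every point. We compare the two charts and then check the other two
hypotheses of Lemma~\ref{lem:criterion}.

\smallskip
\noindent\emph{Step 1. The change of chart.}
On \(X_0\cap X_\infty\), substituting \(q_\infty=q^{-1}\) gives
\[
 dq_\infty=-q^{-2}dq_0,\qquad
 \varphi_\infty=-q^{-2}\varphi_0,\qquad
 \psi_\infty=\psi_0-q^{-1}\varphi_0.
\]
Therefore
\begin{equation}\label{eq:transition}
 \Omega_\infty=q^{-4}\Omega_0.
\end{equation}

\smallskip
\noindent\emph{Step 2. Closedness.}
The coefficients of \(\varphi_j\) and \(\psi_j\) are polynomials in
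\(q_j\). By \eqref{eq:eta} and Proposition~\ref{prop:alpha},
\begin{equation}\label{eq:relatively-closed}
 d\varphi_j\equiv0,\qquad d(\alpha+ic\,\psi_j)\equiv0
 \qquad\text{on }X_j\setminus C_j.
\end{equation}
Thus \(d\Omega_j=0\) on \(X_j\setminus C_j\) by \eqref{eq:factors}, and
on all of \(X_j\) by continuity.

\smallskip
\noindent\emph{Step 3. The dependence on \(c\).}
The four forms \(\psi_j,\varphi_j,\bar\psi_j,\bar\varphi_j\) lie in the
span of \(dw,d\bar w,\eta\), so their product is zero. Hence the real
six-form \(i\,\Omega_j\wedge\overline\Omega_j\) has no term in \(c^2\),
and we may write
\begin{equation}\label{eq:affine}
 \frac{i\,\Omega_j\wedge\overline\Omega_j}{(1+|q_j|^2)^4}=\mu+c\,\nu.
\end{equation}
By \eqref{eq:transition}, the left side does not depend on \(j\). So
\(\mu\) and \(\nu\) are smooth real six-forms on all of \(X\),
independent of \(c\).

We compute \(\nu\) on \(X_j\setminus C_j\), dropping the index \(j\).
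By \eqref{eq:factors}, the coefficient of \(c\) in
\(i\,\Omega\wedge\overline\Omega\) is
\[
 2\RePart\bigl(dq\wedge d\bar q\wedge\alpha\wedge
   \varphi\wedge\bar\psi\wedge\bar\varphi\bigr).
\]
The definitions give
\begin{align*}
 \bar\psi\wedge\bar\varphi
 &=-d\bar w\wedge\eta-\bar q\,dw\wedge d\bar w
   -\bar q^2\,dw\wedge\eta,\\
 \varphi\wedge\bar\psi\wedge\bar\varphi
 &=-(1+|q|^2)^2\,dw\wedge d\bar w\wedge\eta.
\end{align*}
Consequently,
\[
 \nu=\frac{2}{(1+|q|^2)^2}\,
 (i\,dq\wedge d\bar q)\wedge(i\,dw\wedge d\bar w)
 \wedge\RePart\alpha\wedge\eta.
\]
Here \(i\,dq\wedge d\bar q\wedge\eta\) is a local volume form on
\(S^3\), and \(\RePart\alpha\) takes the value \(1\) on the vector field
\(\xi\) tangent to the fibres of \(\sigma\). Thus \(\nu\) has no zero on
\(X^*\). Since \(X^*\) is connected and dense, we can orient \(X\) so
that \(\nu>0\) on \(X^*\) and \(\nu\ge0\) on \(X\).

\smallskip
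\noindent\emph{Step 4. The choice of \(c\).}
At points of \(C_j\), equations \eqref{eq:factors} and
\eqref{eq:affine} give
\[
 \mu=i\,dx\wedge dy_j\wedge dw_j\wedge
      d\bar x\wedge d\bar y_j\wedge d\bar w_j.
\]
This is the coordinate volume form of the chart \((x,y_j,w_j)\), times
a nonzero constant independent of \(j\). The charts \((x,y_0)\) and
\((x,y_\infty)\) give opposite orientations of \(S^4\), by
Proposition~\ref{prop:fibration}. The coordinates \(w_0=w\) and
\(w_\infty=\bar w\) give opposite orientations of \(\T^2\). The two
reversals cancel, so \(\mu\) has one and the same sign
\(\delta\in\{1,-1\}\) on \(C_0\cup C_\infty\).

The compact set \(K=\{\delta\mu\le0\}\) therefore lies in \(X^*\).
Choose \(N>0\) with \(|\mu/\nu|<N\) on \(K\), and put \(c=\delta N\).
Then
\[
 \delta(\mu+c\,\nu)=\delta\mu+N\nu>0
\]
everywhere: on \(K\) by the choice of \(N\), and outside \(K\) because
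\(\delta\mu>0\) and \(\nu\ge0\). Hence
\(\Omega_j\wedge\overline\Omega_j\) vanishes nowhere.
Lemma~\ref{lem:criterion} gives a complex structure on each \(X_j\),
and the two structures agree on the overlap by \eqref{eq:transition}.
\end{proof}

\section{The fibres and the critical locus}\label{sec:fibres}

We give \(X\) the complex structure of
Proposition~\ref{prop:structure}. At each point, the three factors in
\eqref{eq:factors} are a basis of the \((1,0)\)-covectors. The
assertions about \(g\) follow from this description.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map \(g\) is surjective because \(\sigma\) and \(h\) are. It is
holomorphic because \(dq_j\) has type \((1,0)\) on
\(X_j\setminus C_j\) and vanishes at the points of \(C_j\).

\smallskip
\noindent\emph{The critical locus.}
By Section~\ref{sec:fibration}, the critical locus of \(g\) is
\(C_0\sqcup C_\infty\), and \(g(C_j)=\{j\}\). At a point of \(C_j\),
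the tangent space of \(C_j\) is the common kernel of the
\((1,0)\)-covectors \(dx\) and \(dy_j\). Hence \(C_j\) is a complex
curve in \(X\). Since \(dw_j\) also has type \((1,0)\) at these points,
the diffeomorphism \(w_j:C_j\to\C/(\Z+i\Z)\) is biholomorphic. This
proves (2).

\smallskip
\noindent\emph{The regular fibres.}
For \(q\in\C^*\), the fibre \(Z=g^{-1}(q)=\T^2\times f^{-1}(q)\) is a
compact connected complex surface. The restrictions of
\(\alpha+ic\,\psi_0\) and \(\varphi_0\) form a frame of
\((1,0)\)-forms on \(Z\). By \eqref{eq:relatively-closed}, the exterior
derivatives of these two forms are divisible by the nonzero covector
\(dq\) at each point of \(Z\). The restrictions are therefore closed,
and hence holomorphic. The dual frame consists of two commuting
holomorphic vector fields, which are complete because \(Z\) is compact.
They generate a holomorphic action of \(\C^2\) with open orbits and
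discrete stabilizers. As \(Z\) is connected, there is only one orbit.
Thus \(Z\) is a compact quotient of \(\C^2\) by a discrete subgroup,
that is, a complex two-torus. This proves (1).
\end{proof}

The forms \(\Omega_j\) are invariant under the translations of \(\T^2\)
and under the circle action on \(S^4\). This gives the symmetry noted
after Theorem~\ref{thm:main}.

\begin{remark}\label{rem:comparison}
The form \(\varphi_0\) was suggested by the period matrix of
\cite[Section~3]{GTY}. If \(s_1,\dots,s_4\) are the real period
coordinates there and \(w=s_1+is_3\), then the complex fibre
coordinates satisfy
\[
 \zeta_1+q\zeta_2=w+2iq\,s_4+q^2\bar w.
\]
Differentiating along the fibre, and replacing \(q\) by \(-iq\) and
\(ds_4\) by \(\eta\), gives \(\varphi_0\). We do not claim that the two
threefolds are biholomorphic.
\end{remark}

\medskip
\noindent\textbf{AI Disclosure}.
This paper was written by Claude, an AI system made by Anthropic.

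\begin{thebibliography}{99}

\bibitem{Blanchard}
A. Blanchard, \emph{Sur les vari\'et\'es analytiques complexes},
Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{73} (1956), 157--202.

\bibitem{Calabi}
E. Calabi, \emph{Construction and properties of some \(6\)-dimensional
almost complex manifolds}, Trans. Amer. Math. Soc. \textbf{87} (1958),
407--438.

\bibitem{DKZ}
A. J. Di Scala, N. Kasuya and D. Zuddas, \emph{Non-K\"ahler complex
structures on \(\R^4\)}, Geom. Topol. \textbf{21} (2017), 2461--2473.

\bibitem{Forster}
O. Forster, \emph{Lectures on Riemann Surfaces}, Graduate Texts in
Mathematics 81, Springer, 1981.

\bibitem{GTY}
M. Gao, Z. Z. Tang and W. J. Yan, \emph{A complex structure on
\(\T^2\times S^4\): the genus-one case of Calabi's problem},
preprint (2026), arXiv:2610.06067.

\bibitem{GTY2}
M. Gao, Z. Z. Tang and W. J. Yan, \emph{Complex structures on products
with \(S^4\)}, preprint (2026), arXiv:2611.29987.

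\bibitem{GH}
G. W. Gibbons and S. W. Hawking, \emph{Gravitational multi-instantons},
Phys. Lett. B \textbf{78} (1978), 430--432.

\bibitem{GFL}
S. Guo, E. X. Fang and J. Lu, \emph{A complex structure on
\(S^2\times S^4\)}, preprint (2026), arXiv:2609.05504.

\bibitem{HSSS}
E. Hirst, T. Schettini Gherardini, T. S. R. Silva and J. Stein,
\emph{Learning almost complex and complex structures},
preprint (2026), arXiv:2611.03872.

\bibitem{Hitchin}
N. J. Hitchin, \emph{The geometry of three-forms in six dimensions},
J. Differential Geom. \textbf{55} (2000), 547--576.

\bibitem{HKLR}
N. J. Hitchin, A. Karlhede, U. Lindstr\"om and M. Ro\v{c}ek,
\emph{Hyperk\"ahler metrics and supersymmetry},
Comm. Math. Phys. \textbf{108} (1987), 535--589.

\bibitem{LLZ}
R. Liang, C. Liu and Y. Zhang, \emph{Remarks on the complex structures
on \(\mathbb P^3\) and \(S^2\times S^4\)}, preprint (2026),
arXiv:2608.29651.

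\bibitem{Matsumoto}
Y. Matsumoto, \emph{On \(4\)-manifolds fibered by tori},
Proc. Japan Acad. Ser. A Math. Sci. \textbf{58} (1982), 298--301.

\bibitem{NN}
A. Newlander and L. Nirenberg, \emph{Complex analytic coordinates in
almost complex manifolds}, Ann. of Math. (2) \textbf{65} (1957),
391--404.

\bibitem{Sommese}
A. J. Sommese, \emph{Quaternionic manifolds},
Math. Ann. \textbf{212} (1975), 191--214.

\bibitem{Thurston}
W. P. Thurston, \emph{Some simple examples of symplectic manifolds},
Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.

\end{thebibliography}

\end{document}
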